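\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{Drilling generalized $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
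We prove that every closed orientable generalized $3$--manifold (ENR homology $3$--manifold) is homotopy equivalent to a closed $3$--manifold. Nothing is assumed about the singular set. In particular, Wall's question on three-dimensional Poincar\'e duality groups has a positive answer for the fundamental group of any closed aspherical generalized $3$--manifold. The proof drills out two one-dimensional continua, finds a surface in their complement using an algebraic substitute for the Loop Theorem, and fills both sides of this surface with manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimension two, Poincar\'e duality is enough to recognize a manifold. This holds globally, since $PD(2)$--groups are surface groups \cite{EM,EL}, and locally, since two-dimensional homology manifolds are surfaces. In high dimensions both statements fail. There are $PD(n)$--groups which are not finitely presented \cite{Davis}, and closed ENR homology manifolds which do not even have the homotopy type of a closed manifold \cite{BFMW}. Dimension three is the subject of two long-standing conjectures. The first was posed as a question by Wall \cite[Question G2]{Wall}.

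\begin{conjecture}\label{conj:Wall}
Every $PD(3)$--group is the fundamental group of a closed aspherical $3$--manifold.
\end{conjecture}

For hyperbolic groups this is the torsion-free case of the Cannon Conjecture. Groves, Ha\"issinsky, Manning, Osajda, Sisto and Walsh \cite{GHMOSW} reduced the residually finite Cannon Conjecture to a relative version, and a proof of the Cannon Conjecture has since been announced \cite{OAI}.

The second conjecture is the local counterpart of the first. It belongs to Cannon's programme for recognizing manifolds \cite{Cannon}; see the survey \cite{Repovs}. A \emph{generalized $3$--manifold} is a Euclidean neighborhood retract $X$ with $H_*(X,X\ssm x;\Z)\cong H_*(\R^3,\R^3\ssm 0;\Z)$ for every $x\in X$. We call it \emph{closed} if it is compact and connected.

\begin{conjecture}[Resolution Conjecture]\label{conj:Res}
Every generalized $3$--manifold is the image of a $3$--manifold under a proper cell-like map.
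\end{conjecture}

Given the Poincar\'e Conjecture, this is known when the set of non-manifold points is zero-dimensional \cite{BL,BM,Th1}, and under certain general position hypotheses \cite{Th2,DT}. However, a generalized $3$--manifold may be singular everywhere and contain no embedded disc \cite{DW}. To our knowledge it was not known whether the fundamental group of a closed generalized $3$--manifold must be a $3$--manifold group.

Cell-like maps between these spaces are homotopy equivalences. We prove the resulting prediction of Conjecture~\ref{conj:Res}.

\begin{thmA}\label{thm:main}
Every closed orientable generalized $3$--manifold is homotopy equivalent to a closed $3$--manifold.
\end{thmA}

We borrow the strategy of \cite{GHMOSW}: drill to obtain a Haken object, recognize that object, and fill. That paper drills out a single geodesic. We drill out so much that the remainder becomes one-dimensional from the point of view of the homotopy type of $X$. This lets us pass to locally indicable quotients without losing any of $\pi_1X$. (A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.) The price is that duality survives only with rational coefficients.

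\begin{definition}\label{def:pair}
A \emph{rational pair} $(K,\Sigma)$ consists of a connected aspherical complex $K$ and a subcomplex $\Sigma$ which is a nonempty closed oriented surface, subject to the following condition. There is $\mu\in H_3(K,\Sigma;\Q)$ with $\partial\mu=[\Sigma]$ such that
\[ \cap\,\mu\colon H^k(K;\cM)\to H_{3-k}(K,\Sigma;\cM)\]
is an isomorphism for all $k$ and all $\Q[\pi_1K]$--modules $\cM$. The surface $\Sigma$ need not be connected or $\pi_1$--injective.
\end{definition}

Theorem~\ref{thm:main} rests on two technical results, one for drilling and one for filling.

\begin{thmA}\label{thm:drill}
Let $X$ be a closed oriented generalized $3$--manifold. There are rational pairs $(K_1,F)$ and $(K_2,F)$, with $F$ connected and each $\pi_1K_i$ locally indicable, and a map $X\to K_1\cup_FK_2$ such that:
\begin{enumerate}
\item it induces an isomorphism of fundamental groups; and
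\item the Mayer--Vietoris boundary of the image of $[X]$ generates $H_2(F;\Z)$.
\end{enumerate}
\end{thmA}

\begin{thmA}\label{thm:fill}
A rational pair $(K,\Sigma)$ with $\pi_1K$ locally indicable is homotopy equivalent, relative to $\Sigma$, to a compact $3$--manifold with boundary $\Sigma$.
\end{thmA}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:fill} to both pairs from Theorem~\ref{thm:drill}, and glue the two manifolds along $F$. This gives a closed oriented $3$--manifold $M$ and a degree one map $X\to M$ which identifies the two fundamental groups with a group $G$. For $k=0,1$, duality identifies the homology of both universal covers in degree $3-k$ with $H^k(G;\Z G)$, compatibly with the map. Whitehead's theorem completes the proof.
\end{proof}

This argument uses neither the Cannon Conjecture nor the Geometrization Theorem. Adding the latter gives the following.

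\begin{corA}\label{cor:Wall}
Suppose that $G$ acts freely, properly and cocompactly on a contractible generalized $3$--manifold. Then $G$ is the fundamental group of a closed aspherical $3$--manifold. If $G$ contains no $\Z^2$, it is a uniform lattice in $\mathrm{Isom}(\mathbb H^3)$.
\end{corA}

\begin{proof}
Theorem~\ref{thm:main} applies to the quotient by the orientation-preserving subgroup. A $PD(3)$--group which contains the group of a closed aspherical $3$--manifold is itself such a group; see \cite[Section 5]{Hil1}. The last assertion is geometrization.
\end{proof}

\begin{corA}\label{cor:finite}
A finite group which acts freely on a closed simply connected generalized $3$--manifold acts freely and orthogonally on $S^3$.
\end{corA}

\begin{proof}
The action preserves orientation, by the Lefschetz fixed point theorem. Apply Theorem~\ref{thm:main} and geometrization to the quotient.
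\end{proof}

\begin{remark}\label{rem:limits}
We do not prove either of the two conjectures. Our homotopy equivalence comes with no metric control, so it does not yield a cell-like map. For a general $PD(3)$--group, the complement of a tube in a classifying space satisfies duality only up to a bounded change of radius, whereas our argument needs exact duality. Corollary~\ref{cor:Wall} does show that, to prove Conjecture~\ref{conj:Wall}, it suffices to realize the group by a generalized manifold, however singular.
\end{remark}

Section~\ref{sec:outline} sketches the proofs and gives the sources of the ideas, and Section~\ref{sec:background} collects the results we quote. Sections~\ref{sec:deep} and~\ref{sec:unfold} establish our substitute for the Loop Theorem. It is applied in Section~\ref{sec:fill} to prove Theorem~\ref{thm:fill}, and in Section~\ref{sec:drill} to prove Theorem~\ref{thm:drill}. Section~\ref{sec:notation} lists the notation.

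\section{Outline of the proofs of Theorems \ref{thm:drill} and \ref{thm:fill}}\label{sec:outline}

Dimension theory provides two continua $L_1,L_2\subset X$ which behave like the spines of a Heegaard splitting. Let $X^\circ$ be their complement, and let $W$ be the largest locally indicable quotient of $\pi_1X^\circ$. A compact set separating $L_1$ from $L_2$ gives a splitting of $W$ over finitely generated subgroups. In a manifold we would take this set to be a surface and compress it. The main task is to achieve the same effect algebraically.

We first show that the edge groups are of type $FP$ over $\Q$ (Proposition~\ref{prop:FP}). Duality bounds the von Neumann dimension of the relation module. The idea of deducing finite generation of a projective module from such a bound is due to Jaikin-Zapirain and Linton \cite{JZL}. It follows, as in the algebraic core theorem of Kapovich and Kleiner \cite{KK}, that the second cohomology of an edge group counts its deep complementary components. The edge group is a surface group when there is just one such component on each side.

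To reach that situation we repeatedly unfold the splitting. The complexity which decreases is the distance in the Bass--Serre tree over which one edge group can disconnect the half-space of another. This induction was suggested by the nilpotence arguments of Waldhausen and Cappell \cite{Wald,Cap}. The outcome is Theorem~\ref{thm:split}. It produces the surface $F$, and the two sides of $F$ give Theorem~\ref{thm:drill}.

For Theorem~\ref{thm:fill} we follow the hierarchy programme proposed in \cite{KK} and recalled in \cite{GHMOSW}. Applied equivariantly to the double of a pair, Theorem~\ref{thm:split} yields a surface with boundary along which the pair can be cut. Compressible boundary is removed by cutting along discs. The process stops by Kneser--Haken finiteness, much as for manifolds \cite[Chapter IV]{Jaco}.

\section{Background}\label{sec:background}

\subsection{Locally indicable groups}
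Locally indicable groups are torsion-free, and the class is closed under subgroups, products and extensions. Hence each group $H$ has a smallest normal subgroup $\rad H$ with locally indicable quotient. Closure under extensions gives $H_1(\rad H;\Q)=0$. We use two facts about a locally indicable group $C$.
\begin{enumerate}[(L1)]
\item Every nonzero element of $\Q C$ acts injectively on $\ell^2C$. Linnell \cite{Lin} proved this for right-orderable groups, and $C$ is right-orderable \cite{BH}.
\item A map of projective $\Q C$--modules is injective if the induced map of coinvariants is injective \cite{HS}.
\end{enumerate}

\begin{lemma}\label{lem:acyclic}
Let $Y$ be a connected complex with $H^k(Y;\cM)=0$ for all $k\ge3$ and all $\Q[\pi_1Y]$--modules $\cM$. Let $\widetilde Y$ be the cover corresponding to $\rad\pi_1Y$. If $H_2(Y';\Q)=0$ for some cover $Y'$ between $\widetilde Y$ and $Y$, then $\widetilde Y$ is $\Q$--acyclic.
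\end{lemma}

\begin{proof}
We know that $H_1(\widetilde Y;\Q)=0$. The rational chain complex of $\widetilde Y$ is equivalent to a complex of projective modules in degrees $0,1,2$. Apply (L2) to its top differential and the deck group of $\widetilde Y\to Y'$.
\end{proof}

\subsection{Surface groups}
A \emph{surface group} is the fundamental group of a closed aspherical surface. A torsion-free virtual surface group is a surface group \cite{EM,EL}. We also need the following.
\begin{enumerate}[(S1)]
\item If $J$ is of type $FP_2$ over $\Q$ and $H^2(J;\Q J)$ has a nonzero finite-dimensional invariant subspace, then $J$ is virtually a surface group \cite{Bow}.
\item A minimal action without inversions of an orientable surface group on a simplicial tree, with cyclic edge stabilizers, is dual to a system of disjoint essential simple closed curves \cite[Theorem III.2.6]{MS}.
\end{enumerate}

\subsection{Tracks}
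For tracks and their dual trees see \cite{DD}. A set of vertices in a complex is called connected if it spans a connected subgraph.

\begin{lemma}\label{lem:bond}
Let $H$ act freely on a connected, locally finite triangle complex $\Xi$ with $H_1(\Xi;\Q)=0$. Suppose that $H$ preserves a connected set $E$ of vertices with connected complement, both nonempty. If the edges leaving $E$ form finitely many $H$--orbits, then $H$ is finitely generated.
\end{lemma}

\begin{proof}
Join the midpoints of the edges leaving $E$ across the triangles, to get a two-sided graph. Each component of this graph separates $\Xi$, because $H^1(\Xi;\Q)=0$. Since $E$ and its complement are connected, there is only one component. The group $H$ acts on it freely and cocompactly.
\end{proof}

\subsection{Generalized manifolds}
A generalized $3$--manifold has covering dimension three. If it is oriented, its open subsets satisfy Poincar\'e and Alexander duality with arbitrary local coefficients \cite[Chapter V]{Bredon}. Like every locally compact ANR, it is properly homotopy equivalent to a locally finite polyhedron \cite{Chapman}. For any sufficiently fine open cover, a canonical map to the nerve has a left homotopy inverse \cite[Chapter IV]{Hu}.

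\section{Deep components}\label{sec:deep}

This section describes how finitely generated subgroups separate a space with three-dimensional duality. The results are needed both for the double of a rational pair and for a drilled generalized manifold. The following setting covers both cases, and is in force until the end of Section~\ref{sec:unfold}.

\begin{assumption}\label{ass}
The group $W$ has a locally indicable normal subgroup $D$ of finite index, and $\varphi\colon W\to\Z$ is a homomorphism. It acts freely on a connected, locally finite simplicial $2$--complex $\Xi$ with $H_1(\Xi;\Q)=0$. There is a simplicial map $u\colon\Xi\to\R$, constant on all but finitely many orbits of edges, with $u(wx)=u(x)+\varphi(w)$. One of the following holds.
\begin{itemize}
\item \emph{Closed case:} $W\backslash\Xi$ is finite and $\varphi\ne0$.
\item \emph{Open case:} $\varphi=0$, $u(\Xi)=[0,1]$, and both $u^{-1}(0)$ and $u^{-1}(1)$ contain infinitely many orbits of vertices.
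\end{itemize}
Call a finitely generated subgroup of $\ker\varphi$ \emph{admissible}. Every admissible $C\le D$ has $\mathrm{cd}_\Q C\le2$, and there are isomorphisms
\begin{equation}\label{eq:dual}
H_2(C;\cM)\cong H^1_c(C\backslash\Xi;\cM),
\end{equation}
natural in the $\Q C$--module $\cM$.
\end{assumption}

A set of cells is \emph{$C$--finite} if it lies in finitely many $C$--orbits. A class on the right of \eqref{eq:dual} is represented by $df$, where $f\colon\Xi^{(0)}\to\cM$ is a function such that $df$ is equivariant and has $C$--finite support. The class vanishes exactly when $f$ can be chosen equivariant with $C$--finite support. Taking $C=1$ shows that $\Xi$ has one end.

Let $N$ be a nonempty, $C$--invariant, $C$--finite set of vertices. By the components of $\Xi\ssm N$ we mean those of the graph spanned by the other vertices. They form finitely many $C$--orbits. A component is \emph{deep} if it is not $C$--finite.

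\subsection{Finiteness}
Let $C\le D$ be admissible, with $d$ generators. There is a resolution
\[0\to P\to(\Q C)^d\to\Q C\to\Q\to0\]
by right modules in which $P$ is projective. Thus $H_2(C;\cM)$ is the kernel of $P\otimes\cM\to\cM^d$, with tensor products taken over $\Q C$.

\begin{lemma}\label{lem:support}
Given $x_1,\dots,x_m\in P$, there is a set $N$ as above with the following property. For every $\cM$, each element of $H_2(C;\cM)$ of the form $\sum x_j\otimes m_j$ is represented by some $df$ with $f$ constant on each component of $\Xi\ssm N$.
\end{lemma}

\begin{proof}
Let $(a_{ij})_i$ be the image of $x_j$ in $(\Q C)^d$. Let $\cM_0$ be the module with generators $y_j$ and relations $\sum_ja_{ij}y_j=0$. Choose $N$ for the single class $\sum x_j\otimes y_j\in H_2(C;\cM_0)$. Every class in the statement is the image of this one under a homomorphism $\cM_0\to\cM$, so the lemma follows from naturality.
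\end{proof}

\begin{proposition}\label{prop:FP}
Every admissible $C\le D$ is of type $FP$ over $\Q$.
\end{proposition}

\begin{proof}
We may assume that $C$ is infinite. Put $\cM=\ell^2C$. We use the additive dimension function on modules over the group von Neumann algebra \cite[Chapter 6]{Luck}, for which $\dim\cM=1$. We claim that $V=\sum_{j=1}^m x_j\otimes\cM$ has dimension at most $2d$, for any $x_1,\dots,x_m\in P$.

Take $N$ from Lemma~\ref{lem:support}. Consider the module of functions $f$ which are constant on the components of $\Xi\ssm N$ and have $df$ equivariant. For $c\in C$, the difference $f(cx)-cf(x)$ is independent of $x$. Evaluating it on the generators defines a homomorphism from this module to $\cM^d$.

Suppose that $f$ lies in the kernel, so that $f$ is equivariant. Since $\Xi$ has one end, infinitely many edges leave any deep component $Y$. They form finitely many orbits under the stabilizer of $Y$, so this stabilizer is infinite. It fixes $f(Y)\in\ell^2C$, and therefore $f(Y)=0$. Thus $f$ has $C$--finite support and $[df]=0$. It follows that $\dim(V\cap H_2(C;\cM))\le d$, which proves the claim.

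Choose the $x_j$ so that $\dim V$ is within $1/2$ of its supremum. Embed $P$ as a summand of a free module, and let $\lambda\colon P\to\Q C$ be a coordinate which vanishes on every $x_j$. If $\lambda(x)\ne0$, then $\lambda\otimes1$ kills $V$ and, by (L1), maps $x\otimes\cM$ onto a module of dimension one. Adjoining $x$ would then raise $\dim V$ by one, which is impossible. So only finitely many coordinates are nonzero on $P$, and $P$ is finitely generated.
\end{proof}

The next lemma is the version of the stability theorem of \cite{KK} that we need.

\begin{lemma}\label{lem:stable}
For each admissible $C$ there is a connected, $C$--invariant, $C$--finite set $N=N(C)$ with the following property. If $f$ is a function from $\Xi^{(0)}$ to a rational vector space and $df$ has $C$--finite support, then $f$ agrees, off a $C$--finite set, with a function constant on each component of $\Xi\ssm N$.

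If $C\le D$ and $\cY$ is the set of deep components, then
\begin{equation}\label{eq:H2}
H^2(C;\Q C)\cong\ker(\Q\cY\to\Q)
\end{equation}
as $C$--modules.
\end{lemma}

\begin{proof}
The first property survives enlarging $N$, so we may assume $C\le D$. Apply Lemma~\ref{lem:support} to a finite generating set of $P$. For $\cM=\operatorname{Hom}_\Q(\Q C,V)$, equivariant $\cM$--valued cochains are the same as arbitrary $V$--valued cochains. This proves the first assertion, and identifies the right side of \eqref{eq:dual} with $V^{\cY}/V$. Since $P$ is finitely generated and projective, the left side is $\operatorname{Hom}_\Q(H^2(C;\Q C),V)$. These identifications are equivariant and natural in $V$, which gives \eqref{eq:H2}.
\end{proof}

\subsection{Walls}
We compare deep components of different subgroups by regarding them all as subsets of one set. Let $\Omega$ be the set of edge rays in $\Xi$ which project to proper rays in $\R\times(W\backslash\Xi)$, the first coordinate being $u$. For admissible $C$ and any $b$, a ray in $\Omega$ eventually avoids the union of the sets $gN(C)$ with $|\varphi(g)|\le b$.

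There is a constant $t$, depending on $C$, such that every vertex starts a ray in $\Omega$ which avoids $N(C)$ after time $t$. In the closed case, use cocompactness to move steadily up or down. In the open case, lift a ray which leaves the finite image of $N(C)$ in $W\backslash\Xi$. A deep component has vertices arbitrarily far from $N(C)$, so it contains a ray from $\Omega$.

From now on a \emph{deep component} $Y$ of $C$ is identified with the set of rays which end in it, and $|Y|$ denotes its set of vertices. The deep components of $C$ partition $\Omega$. We say that $C$ \emph{separates} two rays if they lie in different deep components.

\begin{definition}
A \emph{wall} is a pair $(V,C)$, where $C$ is admissible and $V$ is a nonempty, proper, $C$--invariant subset of $\Omega$ which is a union of deep components of $C$.
\end{definition}

By Lemma~\ref{lem:stable}, if a vertex set has $C$--finite coboundary then the rays ending in it form a union of deep components of $C$. In particular, suppose that the deep components of $C$ are partitioned $C$--invariantly into at least two classes. Each class has $H$--finite coboundary, where $H$ is its stabilizer in $C$. So it forms a wall with $H$, provided that $H$ is finitely generated.

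\begin{lemma}\label{lem:basic}
Let $C$ be admissible.
\begin{enumerate}
\item\label{b:finite} Given $\xi,\eta\in\Omega$ and $b$, there are only finitely many cosets $gC$ with $|\varphi(g)|\le b$ such that $gCg^{-1}$ separates $\xi$ from $\eta$.
\item\label{b:stab} The stabilizer in $C$ of a deep component $Y\ne\Omega$ is finitely generated, and contains a one-ended admissible subgroup.
\item\label{b:nocut} Let $(V,C)$ be a wall, and let $Y\subset V$ be a deep component of any admissible $C'$. Then $Y$ lies in one deep component of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{b:finite} Tails of $\xi$ and $\eta$ avoid all the relevant sets $gN(C)$. A finite path joining these tails meets $gN(C)$ for only finitely many cosets.

\eqref{b:stab} The complement of $|Y|$ is connected, because $N(C)$ is. So the stabilizer $S$ is finitely generated by Lemma~\ref{lem:bond}. It has at least two deep components, so $S\cap D$ is not free, by \eqref{eq:H2}. By the theorems of Grushko and Stallings, $S\cap D$ has a one-ended free factor.

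\eqref{b:nocut} We claim that $N(C)\cap|Y|$ is $C'$--finite. Otherwise there are a vertex $x$ and elements $c_i\in C$ with $c_ix\in|Y|$ and $d(c_ix,N(C'))\to\infty$. Choose a ray $\xi\notin V$ starting at $x$. All $C$--translates of some tail of $\xi$ avoid $N(C')$. For large $i$ the whole ray $c_i\xi$ therefore avoids $N(C')$, so $c_i\xi\in Y\subset V$. This contradicts the invariance of $V$.

Hence, for each deep component $Y_1$ of $C$, the set $|Y|\cap|Y_1|$ has $C'$--finite coboundary. By Lemma~\ref{lem:stable}, $Y\cap Y_1$ is empty or equal to $Y$.
\end{proof}

Let $\Theta(C)$ be the graph whose vertices are the deep components of $C$. Two of them are adjacent if some one-ended finitely generated subgroup of $C$ preserves both.

\begin{lemma}\label{lem:theta}
The graph $\Theta(C)$ is a forest with finitely many $C$--orbits of edges, and its edge stabilizers are virtually surface groups. A one-ended finitely generated subgroup of $C$ which preserves a subtree virtually fixes a vertex of that subtree.
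\end{lemma}

\begin{proof}
We may assume that $C\le D$. By Mayer--Vietoris,
\[H^2(C;\Q C)=\bigoplus_JH^2(J;\Q J),\]
where $J$ runs over all conjugates of the one-ended Grushko factors. A one-ended finitely generated subgroup $F$ lies in a unique $J$ and permutes the other summands freely. So any element fixed by $F$ lies in $H^2(J;\Q J)$.

Suppose that $F$ has infinite index in $J$. As $J$ has one end, dualizing a resolution gives an exact sequence
\[0\to\Q J\to(\Q J)^d\to P^*\to H^2(J;\Q J)\to0.\]
The cohomology of $F$ with projective coefficients vanishes in degrees $0$ and $1$. Hence $H^2(J;\Q J)^F$ embeds in the kernel of $H^2(F;\Q J)\to H^2(F;\Q J)^d$. This kernel consists of the $J$--invariants of the induced module $H^2(F;\Q F)\otimes_{\Q F}\Q J$, and so is zero.

Now let $F$ preserve distinct deep components $Y$ and $Y'$. By \eqref{eq:H2} it fixes the nonzero element $Y-Y'$. So $F$ has finite index in $J$, and $J$ is a surface group by (S1). Its summand is then the line spanned by $Y-Y'$. Distinct edges give distinct summands, so there are no cycles and finitely many orbits of edges. The stabilizer of our edge lies between $F$ and $J$.

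Finally, let $F\le J$ be one-ended and preserve a subtree. If the subtree has an edge belonging to $J$, then $F$ preserves that edge. Otherwise $F$ acts with trivial edge stabilizers, and fixes a vertex because it has one end.
\end{proof}

\section{Unfolding a splitting}\label{sec:unfold}

In this section we turn the splitting of $W$ defined by $u$ into a splitting over virtual surface groups. The result is Theorem~\ref{thm:split}.

\subsection{Connected sets of rays}
Two different walls can have a deep component in common, and this could make their unfoldings cross. The third clause of the next definition is there to prevent it.

\begin{definition}\label{def:conn}
The \emph{connected} subsets of $\Omega$ form the smallest family such that:
\begin{enumerate}[(C1)]
\item every deep component of an admissible subgroup is connected;
\item a union of connected sets with a common point is connected;
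\item if a one-ended admissible subgroup preserves each of two connected sets, then their union is connected.
\end{enumerate}
A union of connected sets is partitioned by its maximal connected subsets, which we call its \emph{components}.
\end{definition}

\begin{lemma}\label{lem:conn}
Let $(V,C)$ be a wall.
\begin{enumerate}
\item\label{c:comp} The components of $V$ correspond to those of the subgraph of $\Theta(C)$ spanned by $V$. They form finitely many $C$--orbits, and each forms a wall with its stabilizer in $C$.
\item\label{c:inv} If $Z$ is connected and $C$--invariant, then $Z\cup V$ is connected.
\item\label{c:face} Let $(V',C')$ be a wall such that $\Omega\ssm V$ lies in a component $\fc'$ of $V'$. Then every component of $V$ which is contained in $V'$ is contained in $\fc'$.
\item\label{c:surf} If $V$ and $\Omega\ssm V$ are connected, then $C$ is virtually a surface group.
\end{enumerate}
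\end{lemma}

\begin{proof}
\eqref{c:comp} Call the union of the vertices of a component of this subgraph a class. Classes are connected. Conversely, consider the sets $Z\subset\Omega$ which are either not contained in $V$ or contained in one class. They satisfy (C1), by Lemma~\ref{lem:basic}\eqref{b:nocut}, and they clearly satisfy (C2).

For (C3), suppose that $F$ preserves subsets $Z,Z'$ of two different classes. Choose $\xi\in Z$ and $\eta\in Z'$. Then $gCg^{-1}$ separates $\xi$ from $\eta$ for every $g\in F$. By Lemma~\ref{lem:basic}\eqref{b:finite}, $F\cap C$ has finite index in $F$. It preserves both classes, so by Lemma~\ref{lem:theta} it virtually fixes a vertex in each. These vertices are adjacent, a contradiction. Thus each connected subset of $V$ lies in a class.

The stabilizer of a class acts cocompactly on a tree with finitely generated vertex stabilizers, so it is finitely generated.

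\eqref{c:inv} By Lemma~\ref{lem:basic}\eqref{b:stab} and (C3), $Z\cup Y$ is connected for each deep component $Y\subset V$.

\eqref{c:face} Suppose that $\fd$ is a counterexample. The component of $V'$ containing $\fd$ misses $\fc'$, so it lies in $V$ and equals $\fd$. By Lemma~\ref{lem:basic}\eqref{b:stab}, a one-ended $F\le C'$ preserves $\fd$. Choose $\xi\in\fd$ and $\eta\notin\fd$. Each $gCg^{-1}$ with $g\in F$ separates them, so $F\cap C$ has finite index in $F$. This subgroup preserves $V$ and $V'$, hence also $\fc'$. By (C3), $\fd\cup\fc'$ is connected, a contradiction.

\eqref{c:surf} The two sides span disjoint $C$--invariant subtrees of $\Theta(C)$. A one-ended subgroup of $C$ virtually fixes a vertex in each, so an edge joins them. This edge is unique because $\Theta(C)$ is a forest, and so $C$ stabilizes it.
\end{proof}

\subsection{Wall trees}
An oriented edge $f$ of a tree \emph{follows} $e$ if $f$ starts where $e$ ends and $f\ne\bar e$. A \emph{path} is a sequence of edges, each following the previous one.

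\begin{definition}\label{def:walltree}
A \emph{wall tree} is a $W$--tree $T$, with a finite nonzero number of orbits of edges, together with:
\begin{itemize}
\item an equivariant simplicial \emph{height} map $T\to\R$ which collapses no edge;
\item equivariantly chosen walls $(U(e),W_e)$ for the oriented edges, such that $U(\bar e)=\Omega\ssm U(e)$, and $U(f)\subset U(e)$ whenever $f$ follows $e$.
\end{itemize}
An edge is \emph{positive} if height increases along it. Let $r_+(T)$ be the supremum of the lengths $k$ of paths $e_1,\dots,e_k$ such that $e_k$ is positive and $U(e_k)$ does not lie in one component of $U(e_1)$. It is $0$ if there is no such path. Define $r_-(T)$ in the same way, with $e_k$ negative.
\end{definition}

By Lemma~\ref{lem:basic}\eqref{b:finite}, any two rays are separated by $W_e$ for only finitely many edges $e$ of bounded height. We refer to this as \emph{local finiteness}.

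\begin{lemma}\label{lem:pieces}
Suppose that $r=r_+(T)$ is finite and $r\ge\max\{r_-(T),1\}$. The sets $U(e)$, for $e$ positive, can be partitioned equivariantly into \emph{pieces} so that the following hold.
\begin{enumerate}[\rm(P1)]
\item Each piece of $e$ is a union of components of $U(e)$ and has finitely generated stabilizer in $W_e$. For every path $e_1,\dots,e_r=e$, it lies in one component of $U(e_1)$.
\item If $f$ follows $e$, then $U(f)$ lies in one piece of $e$.
\item If $e\ne e'$ are positive edges with the same terminal vertex, then the piece of $e$ containing $U(\bar e')$ and the piece of $e'$ containing $U(\bar e)$ together cover $\Omega$.
\item If $A\ne A'$ are pieces of $e$, then $A'$ lies in a connected subset of $\Omega\ssm A$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a partition without finite generation.}
Put two points of $U(e)$ in the same \emph{block} if they lie in the same component of $U(e_1)$ for every path $e_1,\dots,e_r=e$. Blocks satisfy (P1), apart from finite generation. They satisfy (P2), because $r_\pm(T)\le r$. They satisfy (P4), because distinct blocks lie in distinct components of some $U(e_1)$.

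Suppose that (P3) fails at $\xi$. Then there are paths $e_1,\dots,e_r=e$ and $e_1',\dots,e_r'=e'$ such that $\xi$ lies neither in the component $\fc$ of $U(e_1)$ containing $U(\bar e')$, nor in the component $\fc'$ of $U(e_1')$ containing $U(\bar e)$. The component of $\xi$ in $U(e_1)$ misses $\fc$, so it is contained in $U(e_1')$. By Lemma~\ref{lem:conn}\eqref{c:face} it lies in $\fc'$, a contradiction.

It remains to refine the blocks so that their stabilizers become finitely generated.

\emph{Step 2: finitely many conditions ensure \textup{(P2)} and \textup{(P3)}.}
By a \emph{condition} we mean a requirement that two given components in one block belong to the same piece.

For an oriented edge $f$, the finitely generated group $W_f$ has finitely many orbits of components in $U(f)$. So there are finitely many pairs of rays in $U(f)$ whose $W_f$--translates link all these components together. By local finiteness, each pair lies in one component of $U(e)$ for all but finitely many of the edges $e$ which $f$ follows. Hence finitely many $W$--orbits of conditions ensure (P2).

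Given (P2), suppose that (P3) fails at $\xi$. The component of $\xi$ in $U(e)$ then lies in $U(e')$, and conversely. So $\xi$ lies in a set $\fd$ which is a component of both. By local finiteness, only finitely many $e'$ occur in this way for given $(e,\fd)$. Thus there are finitely many orbits of such triples $(e,e',\fd)$. By Step 1, after exchanging $e$ and $e'$ if necessary, $\fd$ is in the same block of $e$ as $U(\bar e')$. One condition for each orbit now ensures (P3).

\emph{Step 3: bad edges.}
Fix an orbit representative $e$ and put $C=W_e$. Call the components of $U(e)$ and of $U(\bar e)$ \emph{colors}. Color the vertices of each deep component of $C$ accordingly, and extend this $C$--equivariantly to all vertices of $\Xi$.

Add finitely many $C$--orbits of edges to $\Xi$ so that the vertices of each color form a connected set, and so that the two colors in each condition of Step 2 are adjacent. This is possible because colors have finitely generated stabilizers. Do this by repeatedly attaching a triangle along a path of length two. The resulting complex $\Xi'$ is locally finite and has $H_1(\Xi';\Q)=0$. Only finitely many $C$--orbits of its edges join different colors.

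Let $\beta$ be a block of $e$. An edge of $\Xi'$ is \emph{bad} for $\beta$ if its ends have different colors which do not lie in a common component of $\Omega\ssm\beta$. We claim that each edge is bad for only finitely many blocks.

Choose rays $\xi,\eta$ in its two colors. Consider the pairs $(e_1,\fd)$, where $e_1$ begins a path of length $r$ ending with $e$ and $\fd$ is a component of $U(e_1)$. By Lemmas~\ref{lem:conn}\eqref{c:comp} and~\ref{lem:basic}\eqref{b:finite}, all but finitely many pairs have a stabilizer which does not separate $\xi$ from $\eta$. For such a pair, either both rays lie in $\fd$, or both lie in a connected set disjoint from $\fd$.

Now $\beta$ is determined by the components $\fd(e_1)\supset\beta$. If our edge is bad for $\beta$, then for each $e_1$ either $(e_1,\fd(e_1))$ is one of the finitely many exceptions, or $\fd(e_1)$ is the component containing $\xi$. This leaves finitely many possibilities for $\beta$, and proves the claim. It follows that the bad edges for $\beta$ form finitely many orbits under its stabilizer $C_\beta$.

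\emph{Step 4: the pieces.}
Fix $\beta$. In the $1$--skeleton of $\Xi'$, contract every edge which is not bad, to get a connected graph $\Delta$. Its \emph{inner} vertices are the colors in $\beta$. Every other vertex $b$ is \emph{outer}, and is a union of colors lying in one component $\hat b$ of $\Omega\ssm\beta$.

Group the bad edges into \emph{clusters}, using the equivalence relation generated by lying in a common triangle or having a common inner vertex. A \emph{piece} is the union of the inner vertices of a cluster, when this is nonempty. All the conditions of Step 2 hold. The stabilizer of a piece acts with finitely many orbits on the edges of its cluster. These edges are linked through triangles and through inner vertices, whose stabilizers are finitely generated. So the stabilizer is finitely generated, and (P1)--(P3) hold.

It remains to check (P4) for two pieces $A,A'\subset\beta$. Clusters are connected subgraphs of $\Delta$ which meet only in outer vertices. Their cycles span $H_1(\Delta;\Q)$, since the boundaries of triangles do. So the incidence graph of clusters and outer vertices is a tree. In particular, some outer vertex $b$ separates $A$ from $A'$.

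Let $E$ be a component of $\Delta\ssm b$, and let $H\le C_\beta$ be the stabilizer of $(b,E)$. The edges from $b$ to $E$ form finitely many $H$--orbits, so $H$ is finitely generated by Lemma~\ref{lem:bond}. The union of the colors in $E$ therefore forms a wall with $H$. By Lemma~\ref{lem:conn}\eqref{c:inv}, its union with $\hat b$ is connected. Taking the union over those $E$ which meet $A'$, we get a connected set which contains $A'$ and misses $A$.
\end{proof}

\begin{lemma}\label{lem:unfold}
In the setting of Lemma~\ref{lem:pieces}, there is a wall tree $T'$ whose positive edges are the pairs $(e,A)$, with $A$ a piece of $e$. The edge $(e,A)$ has the same height as $e$, and $U(e,A)=A$. Moreover $r_+(T')<r_+(T)$ and $r_-(T')\le r_-(T)$.
\end{lemma}

\begin{proof}
\emph{Construction.}
Let $v$ be a vertex of $T$, and let $I(v)$ be the set of positive edges ending at $v$. A \emph{slot} at $v$ is either a positive edge starting at $v$, or a pair $(e,A)$ with $e\in I(v)$. A slot $x$ selects a piece $A_e(x)$ of each $e\in I(v)$, as follows:
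\begin{itemize}
\item $A_e(e,A)=A$;
\item $A_e(e',A')$ is the piece containing $U(\bar e')$, if $e'\ne e$;
\item $A_e(f)$ is the piece containing $U(f)$.
\end{itemize}
The vertices of $T'$ over $v$ are the slots, two being identified if they select the same pieces. The edge $(e,A)$ runs from the slot $e$, at the initial vertex of $e$, to the slot $(e,A)$. Write $m(e,e')$ for the piece of $e$ containing $U(\bar e')$. By (P3), for every slot $x$ and all $e\ne e'$ in $I(v)$,
\begin{equation}\label{eq:slot}
A_e(x)=m(e,e')\quad\text{or}\quad A_{e'}(x)=m(e',e).
\end{equation}

\emph{The graph $T'$ is a tree.}
By local finiteness, two slots $x,y$ at $v$ disagree at only finitely many $e$. We join them in $T'$ by induction on this number. Suppose that they disagree at $e$. The slots $x'=(e,A_e(x))$ and $y'=(e,A_e(y))$ are joined by two edges over $e$. If $x$ and $x'$ disagree at $e'$, then $e'\ne e$ and $A_{e'}(x)\ne m(e',e)$. By \eqref{eq:slot} we get $A_e(x)=m(e,e')$, then $A_e(y)\ne m(e,e')$, and then $A_{e'}(y)=m(e',e)$. So $x$ and $y$ also disagree at $e'$. Thus induction applies to $x,x'$, and similarly to $y,y'$. It follows that $T'$ is connected.

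Let $e$ end at $v$. Consider the vertices over $v$ with $A_e=A$, together with all vertices over the branches of $T$ which begin with an edge $f$ following $e$ and satisfying $U(f)\subset A$. The only edge joining this set to its complement is $(e,A)$. Hence every edge separates, and $T'$ is a tree.

The sets $U$ attached to two edges leaving one vertex of $T'$ are disjoint, by the definition of the vertices and by (P3). With (P1), this shows that $T'$ is a wall tree.

\emph{The bounds.}
Let $\varepsilon_1,\dots,\varepsilon_k$ be a path in $T'$, with image $e_1,\dots,e_k$ in $T$. Assume either that $\varepsilon_k$ is positive and $k\ge r$, or that $\varepsilon_k$ is negative and $k>r_-(T)$. We must show that $U(\varepsilon_k)$ lies in one component of $U(\varepsilon_1)$.

If the image backtracks, then some $\varepsilon_j$ is the reverse of an edge $(e,A)$, and $\varepsilon_{j+1}=(e,A')$. In this case (P4) gives what we need.

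Suppose that the image is a path. Any component of $U(e_1)$ which meets $U(\varepsilon_1)$ is contained in it. So it suffices to place $U(\varepsilon_k)$ in one component of $U(e_1)$. If $\varepsilon_k$ is positive, this follows from (P1).

Otherwise $\varepsilon_k$ is the reverse of an edge $(e,A)$, and $U(\bar e)$ lies in a component $\fc'$ of $U(e_1)$. If $k\ge2$, then $U(\bar e_1)\subset U(\bar e_{k-1})\subset A$. The components of $U(e)$ outside $A$ therefore lie in $U(e_1)$, and so in $\fc'$ by Lemma~\ref{lem:conn}\eqref{c:face}. Thus $U(\varepsilon_k)=\Omega\ssm A\subset\fc'$. If $k=1$, then $U(\bar e)$ is connected. Applying Lemma~\ref{lem:conn}\eqref{c:inv} to each component of $U(e)$ outside $A$ shows directly that $\Omega\ssm A$ is connected.
\end{proof}

\subsection{The splitting theorem}

\begin{theorem}\label{thm:split}
Under Assumption~\ref{ass}, there is a wall tree $T$ whose edge stabilizers are all virtually surface groups.

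In the open case, $T$ can be chosen with the following additional property. There is a compact subset of $W\backslash\Xi$, with preimage $L$, and an equivariant assignment of a vertex of $T$ of height $u(E)$ to each component $E$ of $\Xi\ssm L$.
\end{theorem}

\begin{proof}
The components of $u^{-1}(\Z+\frac12)$ are separating tracks, in finitely many orbits. Their stabilizers act cocompactly on them, so are admissible. Let $T_0$ be the dual tree, and let $U(e)$ be the set of rays which end on the side of the track to which $e$ points. The edges with $\emptyset\ne U(e)\ne\Omega$ form a nonempty subtree, and this is a wall tree.

The set $N(W_e)$ has bounded image in $T_0$. If $f$ is far enough from $e$ and points away from it, the corresponding side of the track of $f$ is connected and misses $N(W_e)$. So $U(f)$ lies in one deep component of $W_e$, and $r_\pm$ are finite.

Apply Lemma~\ref{lem:unfold} repeatedly, exchanging the roles of positive and negative edges whenever $r_->r_+$. The sum $r_++r_-$ drops each time, so we reach a tree $T$ with $r_\pm=0$. Every $U(e)$ is then connected, and Lemma~\ref{lem:conn}\eqref{c:surf} applies.

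Consider the open case. For $\xi\in\Omega$, orient each edge $e$ so that $\xi\in U(e)$. At most one of these edges leaves any vertex. There is no infinite directed path, because all its edges would separate $\xi$ from one fixed ray, contrary to local finiteness. So all edges point towards one vertex $v(\xi)$.

Write $u(\xi)$ for the eventual value of $u$ along $\xi$. In the initial tree,
\[\sum_{e\text{ positive}}\bigl(1_{U(e)}(\xi)-1_{U(e)}(\eta)\bigr)=u(\xi)-u(\eta).\]
Unfolding preserves the left side, since the pieces partition $U(e)$. All heights are $0$ or $1$, so $v(\xi)$ has height $u(\xi)$.

Finally, choose the sets $N(W_e)$ equivariantly. Take a compact set in $W\backslash\Xi$ which contains the images of their stars and of the simplices on which $u$ is not constant, and whose complement has only unbounded components. Then $v(\xi)$ depends only on the component of $\Xi\ssm L$ in which $\xi$ ends.
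\end{proof}

\section{Proof of Theorem \ref{thm:fill}}\label{sec:fill}

In this section $(K,\Sigma)$ is a rational pair and $G=\pi_1K$ is locally indicable. We write $\widetilde\Sigma$ for the preimage of $\Sigma$ in the universal cover $\widetilde K$. By duality, the cohomology of $G$ with coefficients in $\Q G$--modules commutes with direct limits and vanishes above degree two. So $G$ is of type $FP$ over $\Q$. We say that the pair \emph{is a manifold} if it satisfies the conclusion of Theorem~\ref{thm:fill}.

If $\Sigma$ contains a sphere, then $H^0(G;\Q G)=H_3(\widetilde K,\widetilde\Sigma;\Q)\ne0$. So $G$ is trivial, $\Sigma$ is connected, and the pair is a ball. We call the pair \emph{incompressible} if each component of $\Sigma$ is aspherical and $\pi_1$--injective.

\subsection{Cutting}
Suppose that $G$ acts on a tree without inversions and with one orbit of edges. Suppose also that $\widetilde\Sigma$ maps equivariantly to this tree, transversely to the midpoints of the edges. The preimage of the midpoints covers a curve system $c\subset\Sigma$, which we assume to be nonempty. It comes with a map $c\to BC$, where $C$ is an edge stabilizer and $BC$ is a $K(C,1)$.

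Form the graph of aspherical spaces for this splitting, using mapping cylinders to include the parts of $\Sigma$. The result is homotopy equivalent to $K$ relative to $\Sigma$, and its edge space $BC\times I$ meets $\Sigma$ in $c\times I$. The Mayer--Vietoris boundary of $\mu$ is a class
\begin{equation}\label{eq:z}
z\in H_2(BC,c;\Q),\qquad\partial z=[c].
\end{equation}

Suppose that $(BC,c)$ can be taken to be $(F,\partial F)$ for a compact surface $F$. We then say that the pair can be \emph{cut along $F$}. The \emph{parts} of the cut are the vertex spaces $K_v$, with closed surfaces $\Sigma_v$ made from subsurfaces of $\Sigma$ and copies of $F$. If all the parts are manifolds, then so is $(K,\Sigma)$.

\begin{lemma}\label{lem:cut}
The parts of a cut are rational pairs.
\end{lemma}

\begin{proof}
By \eqref{eq:z}, $F$ is orientable with fundamental class $z$. By excision, $\mu$ gives classes $\mu_v$ with $\partial\mu_v=[\Sigma_v]$. For any $\Q G$--module, cap products give a ladder of exact sequences which commutes up to sign:
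\[\begin{array}{ccccc}
H^{k-1}(F)&\to&H^k(K)&\to&\bigoplus H^k(K_v)\\
\downarrow&&\downarrow&&\downarrow\\
H_{3-k}(F,\partial F)&\to&H_{3-k}(K,\Sigma)&\to&\bigoplus H_{3-k}(K_v,\Sigma_v).
\end{array}\]
By the five lemma, $(K_v,\Sigma_v)$ satisfies duality for modules restricted from $G$. Every $\Q[\pi_1K_v]$--module is a direct summand of such a module, namely of the one induced from it.
\end{proof}

\subsection{Discs}
For integral pairs, the next lemma follows from work of Crisp and Hillman \cite{Crisp,Hil2}. We give a direct proof over $\Q$.

\begin{lemma}\label{lem:disc}
If some component of $\Sigma$ is not $\pi_1$--injective, the pair can be cut along a disc whose boundary is essential in $\Sigma$.
\end{lemma}

\begin{proof}
By duality, $H^k(K,\Sigma;\Q G)=0$ for $k=1,2$. So restriction is an isomorphism $H^1(G;\Q G)\to H^1_c(\widetilde\Sigma;\Q)$. Classes on the left are exact as ordinary cochains, so every component $\Pi$ of $\widetilde\Sigma$ is planar. None is a sphere. Write $\mathcal E$ and $\mathcal E_\Pi$ for the spaces of ends of $G$ and $\Pi$, and $\mathcal C(\cdot)$ for locally constant rational functions. The isomorphism becomes
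\begin{equation}\label{eq:ends}
\mathcal C(\mathcal E)/\Q\ \cong\ \bigoplus_\Pi\mathcal C(\mathcal E_\Pi)/\Q.
\end{equation}
Some $\Pi$ is not simply connected, so $G$ has more than one end.

If $G\cong\Z$, then $H_1(\widetilde K,\widetilde\Sigma;\Q)=H^2(G;\Q G)=0$. So $\widetilde\Sigma$ is a single annulus and the pair is a solid torus. Otherwise $\mathcal E$ is a Cantor set on which $G$ acts as a convergence group. In particular, no nontrivial element preserves a nonempty proper clopen subset.

By Maskit's planarity theorem \cite{Maskit}, some essential simple closed curve $c\subset\Sigma$ has a power which lifts to a closed curve. As $G$ is torsion-free, $c$ itself lifts. Let $\gamma\subset\Pi$ be a lift with a chosen side. Both of its sides are noncompact. By \eqref{eq:ends} there is a unique $f_\gamma\in\mathcal C(\mathcal E)$ which restricts to the indicator function of the chosen side on $\mathcal E_\Pi$, and to a constant on every other $\mathcal E_{\Pi'}$. Uniqueness gives $f_\gamma^2=f_\gamma$. So $f_\gamma$ is the indicator function of a clopen set $E_\gamma$. Distinct lifts give distinct partitions of $\mathcal E$, by the previous paragraph.

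These sets are nested. If $\gamma$ and $\gamma'$ lie in the same $\Pi$, choose disjoint sides. If they lie in $\Pi\ne\Pi'$, choose sides so that $f_\gamma$ vanishes on $\mathcal E_{\Pi'}$ and $f_{\gamma'}$ vanishes on $\mathcal E_\Pi$. In both cases \eqref{eq:ends} gives $f_\gamma f_{\gamma'}=0$. By Dunwoody's construction \cite[Chapter II]{DD}, the sets $E_\gamma$ are the oriented edges of a $G$--tree with trivial edge stabilizers.

An edge between $E_\gamma$ and $E_{\gamma'}$, with $\gamma,\gamma'\subset\Pi$, must divide $\mathcal E_\Pi$. So it comes from a curve in $\Pi$ between $\gamma$ and $\gamma'$. Thus the tree dual to the lifts in $\Pi$ embeds in our tree. If $\Pi$ contains no lift, no edge divides $\mathcal E_\Pi$. Then no element of its stabilizer has an axis, and this finitely generated stabilizer fixes a vertex. We obtain an equivariant map from $\widetilde\Sigma$ to the tree in which the preimage of the midpoint of $E_\gamma$ is exactly $\gamma$. The edge space is a disc.
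\end{proof}

\subsection{Surfaces with boundary}

\begin{lemma}\label{lem:surface}
An incompressible pair can be cut along a surface in such a way that the group of some component of $\Sigma$ has no fixed point in the corresponding tree.
\end{lemma}

\begin{proof}
Form $W$ from $G$ by amalgamating $S\times\Z/2$ along $S$, for the group $S$ of each component of $\Sigma$. Each plane $\Pi\subset\widetilde\Sigma$, with stabilizer $S_\Pi$, then has an involution $\tau_\Pi\in W$ whose centralizer is $S_\Pi\times\langle\tau_\Pi\rangle$. The group $D=\pi_1(K\cup_\Sigma K)$ has index two in $W$, and is an orientable $PD(3)$--group over $\Q$. The folding map $D\to G$ has free kernel, so $D$ is locally indicable.

By duality, $H^1(K;\Q)\to H^1(\Sigma;\Q)$ is nonzero. Choose $\varphi\colon G\to\Z$ which is nonzero on some $S_{\Pi_1}$, and extend it to $W$ by killing the involutions. Since $W$ is of type $FP_2$ over $\Q$, it acts freely and cocompactly on a connected $2$--complex $\Xi$ with $H_1(\Xi;\Q)=0$. After subdivision there is an equivariant simplicial map $u\colon\Xi\to\R$. Admissible subgroups of $D$ have infinite index, so they have $\mathrm{cd}_\Q\le2$ by Strebel's theorem \cite{Strebel}. Shapiro's lemma and duality for $D$ give \eqref{eq:dual}. We are therefore in the closed case of Assumption~\ref{ass}.

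Let $T$ be the tree from Theorem~\ref{thm:split}. The height map shows that $S_{\Pi_1}$ has no fixed point. Whenever $S_\Pi$ has no fixed point, let $T_\Pi$ be its minimal subtree. The involution $\tau_\Pi$ fixes $T_\Pi$ pointwise, since its fixed set is an $S_\Pi$--invariant subtree.

We claim that $S_\Pi\cap W_e$ is cyclic for each edge $e$ of $T_\Pi$. It has infinite index in $S_\Pi$, so otherwise it is a nonabelian free group. Then $W_e$ is hyperbolic with circle boundary. The involution $\tau_\Pi$ fixes at least three points of this circle, and so acts trivially on it. Hence it lies in a finite normal subgroup of $W_e$, and centralizes a surface subgroup of $D\cap W_e$. That surface group lies in the free group $S_\Pi\cap W_e$, which is absurd.

By (S2), there is an equivariant map $\widetilde\Sigma\to T$ such that the preimage of the midpoint of an edge $e$ consists of one line in each $\Pi$ with $e\subset T_\Pi$. Fix $e\subset T_{\Pi_1}$, and collapse all edges outside $Ge$. Put $C=G_e$, and let $c$ be the corresponding curve system. It remains to show that $(BC,c)$ is a surface.

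Let $\Pi_1,\dots,\Pi_m$ represent the $C$--orbits of planes with $e\subset T_\Pi$, and put $Z_j=C\cap S_{\Pi_j}$. By the normal form theorem, the subgroup of $W_e$ generated by $C$ and the $\tau_{\Pi_j}$ is obtained from $C$ by amalgamating the groups $Z_j\times\Z/2$ along the $Z_j$. Therefore $\pi_1(BC\cup_cBC)$ embeds in the surface group $D\cap W_e$. By \eqref{eq:z} it has nonzero second rational homology, so it is itself an orientable surface group. Its splitting as a double is minimal, since \eqref{eq:z} prevents $c$ from being a single circle which generates $C$. By (S2) this splitting is dual to a system of curves, and so $(BC,c)$ is a compact surface with its boundary.
\end{proof}

\subsection{Termination}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Cutting along a disc as in Lemma~\ref{lem:disc} reduces the sum of the squares of the genera of the boundary components. So if the theorem fails, it fails for an incompressible pair $P_0$.

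Cut $P_0$ as in Lemma~\ref{lem:surface}, and then along discs for as long as possible. One of the resulting parts, say $P_1$, is incompressible and not a manifold. Repeating this gives an infinite sequence $P_0,P_1,\dots$. For each $i$ there is a component $S_i$ of $\partial P_i$ such that
\begin{equation}\label{eq:hyp}
\text{no finite-index subgroup of $\pi_1S_i$ is conjugate in $\pi_1P_i$ into $\pi_1P_{i+1}$.}
\end{equation}

Represent a nonzero multiple of the fundamental class of $P_0$ by a map $h\colon(M,\partial M)\to(P_0,\partial P_0)$ from a compact oriented $3$--manifold. Since $P_0$ and $\partial P_0$ are aspherical, we may cap off boundary spheres and pass to a prime summand on which $h$ has nonzero degree. So we may assume that $M$ is irreducible. By Kneser--Haken finiteness \cite[Chapter III]{Jaco}, there is a number $k(M)$ with the following property: when $M$ is cut along any closed two-sided incompressible surface, all but at most $k(M)$ components are products of a closed surface with an interval.

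Fix $n>k(M)+1$. By inserting collars we may arrange that $P_0\supset P_1\supset\dots\supset P_n$, where the frontiers $\partial P_1,\dots,\partial P_n$ are disjoint bicollared surfaces. These surfaces are aspherical and $\pi_1$--injective, and their complementary regions are aspherical. The usual compression argument \cite[Lemma 6.5]{Hempel} therefore homotopes $h$, relative to $\partial M$, until their preimage is incompressible.

For $1\le i<n$, choose a component $N_i$ of the preimage of $\overline{P_i\ssm P_{i+1}}$ whose boundary has nonzero degree over $S_i$. It represents a nonzero multiple of the fundamental class of $P_i$. This class restricts to a nonzero class in $H_3(P_{i+1},\partial P_{i+1};\Q)$, so some boundary component of $N_i$ maps to $\partial P_{i+1}$. By \eqref{eq:hyp}, $N_i$ is not a product. This gives $n-1>k(M)$ components which are not products, a contradiction.
\end{proof}

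\section{Proof of Theorem \ref{thm:drill}}\label{sec:drill}

Let $X$ be a closed oriented generalized $3$--manifold. We first choose the set to be drilled out. We then find the surface $F$, and check duality on its two sides.

\subsection{Drilling}

\begin{lemma}\label{lem:spines}
There are disjoint continua $L_1,L_2\subset X$ of dimension at most one, graphs $\Gamma_1,\Gamma_2$, and maps $p_1\colon X\ssm L_2\to\Gamma_1$ and $p_2\colon X\ssm L_1\to\Gamma_2$, with the following properties. Put $X^\circ=X\ssm(L_1\cup L_2)$, and let $\sigma\in H_2(X^\circ;\Z)$ be the Mayer--Vietoris boundary of $[X]$.
\begin{enumerate}
\item\label{s:factor} The inclusion of the domain of $p_i$ into $X$ factors through $p_i$ up to homotopy.
\item\label{s:prim} The class $(p_1,p_2)_*\sigma\in H_2(\Gamma_1\times\Gamma_2;\Z)$ is nonzero and primitive.
\item\label{s:H2} The space $X^\circ$ is connected, and $\sigma$ spans $H_2(X^\circ;\Q)$.
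\end{enumerate}
\end{lemma}

\begin{proof}
Write $X$ as a union of four zero-dimensional subsets, and cover each by a family of small, pairwise disjoint open subsets of $X$. Let $V_1$ be the union of the first two families, and $V_2$ the union of the last two. The corresponding nerves are graphs $\Gamma_i$, with canonical maps $p_i\colon V_i\to\Gamma_i$.

The sets $X\ssm V_2$ and $X\ssm V_1$ are disjoint compacta of dimension at most one. By Alexander duality, the complement of any such compactum is connected. So we can enlarge first one and then the other, by adding a null sequence of arcs, to get disjoint continua $L_1$ and $L_2$ of dimension at most one. For the same reason $X^\circ$ is connected.

Let $s\colon X\to[0,1]$ equal $0$ near $L_1$ and $1$ near $L_2$. Then $p=(1-s)p_1+sp_2$ is a canonical map to the nerve of the whole cover, which is a subcomplex of the join $\Gamma_1*\Gamma_2$. If the cover is fine enough, the map to the nerve has a left homotopy inverse. This proves \eqref{s:factor}.

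It also shows that $p_*[X]$ is nonzero and primitive in the homology of the nerve. The join is three-dimensional, so the same is true in
\[H_3(\Gamma_1*\Gamma_2;\Z)=H_1(\Gamma_1;\Z)\otimes H_1(\Gamma_2;\Z)=H_2(\Gamma_1\times\Gamma_2;\Z).\]
Naturality of the Mayer--Vietoris sequence gives \eqref{s:prim}.

By \eqref{s:factor}, the map $H_2(X^\circ;\Q)\to H_2(X;\Q)$ is zero. It is dual to $H^1_c(X^\circ;\Q)\to H^1(X;\Q)$, whose kernel is one-dimensional because $L_1$ and $L_2$ are connected. This proves \eqref{s:H2}.
\end{proof}

Let $W=\pi_1X^\circ/\rad\pi_1X^\circ$, and let $\widetilde X^\circ$ be the corresponding cover of $X^\circ$.

\begin{lemma}\label{lem:Xacyclic}
The space $\widetilde X^\circ$ is $\Q$--acyclic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spines}\eqref{s:prim}, there is a primitive $\alpha\in H^1(X^\circ;\Z)$ such that $\alpha\cap\sigma$ is rationally nonzero. Let $X_\alpha$ be the associated infinite cyclic cover, with deck transformation $t$. In the rational Wang sequence
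\[H_2(X_\alpha)\xrightarrow{\ t-1\ }H_2(X_\alpha)\to H_2(X^\circ)\to H_1(X_\alpha),\]
the last map is injective, since its composite with the map to $H_1(X^\circ)$ is cap product with $\pm\alpha$. So $t-1$ is surjective.

As $X^\circ$ is connected and noncompact, duality shows that its cohomology with local coefficients vanishes above degree two. Hence $H_2(X_\alpha;\Q)$ is a submodule of a free $\Q[t^{\pm1}]$--module, and so it is zero. Now apply Lemma~\ref{lem:acyclic}.
\end{proof}

\subsection{The surface}
Replace $X^\circ$ by a properly homotopy equivalent locally finite polyhedron, and let $\Xi$ be the $2$--skeleton of its $W$--cover. Let $u$ be the lift of a simplicial map to $[0,1]$ which equals $0$ near $L_1$ and $1$ near $L_2$. For every $C\le W$, Lemma~\ref{lem:Xacyclic} and duality for $C\backslash\widetilde X^\circ$ give $\mathrm{cd}_\Q C\le2$ and \eqref{eq:dual}. So we are in the open case of Assumption~\ref{ass}, with $D=W$.

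By Theorem~\ref{thm:split}, some $K(W,1)$ complex $B$ is a finite graph of spaces whose edge spaces are closed aspherical surfaces. Moreover, we can choose the classifying map $X^\circ\to B$, and disjoint connected open neighborhoods $O_i$ of $L_i$, so that $O_i\ssm L_i$ maps into the vertex spaces of height $i-1$.

Form the homotopy pushout
\[X^+=X\cup_{X^\circ}B\ \simeq\ O_1\cup_{O_1\ssm L_1}B\cup_{O_2\ssm L_2}O_2.\]
The map $X\to X^+$ is a rational homology equivalence, by Lemma~\ref{lem:Xacyclic}. It is an isomorphism on fundamental groups, because $\pi_1X^\circ\to\pi_1X$ factors through a free group and so kills $\rad\pi_1X^\circ$.

Each edge surface separates $X^+$. Otherwise it would define a nonzero class in $H^1(X;\Q)$ whose Poincar\'e dual comes from $H_2(B;\Q)=H_2(X^\circ;\Q)$, and is therefore zero. The sets $O_1$ and $O_2$ lie in different complementary regions of these surfaces. So one of the surfaces, say $F$, separates them. We get decompositions into connected spaces
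\[B=B_1\cup_FB_2,\qquad X^+=X_1\cup_FX_2,\qquad X_i=O_i\cup_{O_i\ssm L_i}B_i.\]

The Mayer--Vietoris boundary of $[X]$ in $H_2(F;\Z)$ has the same image as $\sigma$ in $H_2(B;\Z)$. The map $(p_1,p_2)$ factors through $B$ up to homotopy, because $\pi_1(\Gamma_1\times\Gamma_2)$ is locally indicable. By Lemma~\ref{lem:spines}\eqref{s:prim}, $F$ is orientable and
\begin{equation}\label{eq:degree}
\text{the Mayer--Vietoris boundary of $[X]$ generates $H_2(F;\Z)$.}
\end{equation}

\subsection{Duality on the two sides}

\begin{lemma}\label{lem:sides}
Cap product with the image of $[X]$ in $H_3(X_i,F;\Q)$ gives isomorphisms $H^k(X_i;\cM)\cong H_{3-k}(X_i,F;\cM)$ for all $\Q[\pi_1X_i]$--modules $\cM$.
\end{lemma}

\begin{proof}
Write $H^k(B_i,\infty)$ for the direct limit, over open neighborhoods $O\subset O_i$ of $L_i$, of the relative cohomology of the map $O\ssm L_i\to B_i$. Define $H^k(B,\infty)$ in the same way, using both $L_1$ and $L_2$. For $\Q W$--modules, Lemma~\ref{lem:Xacyclic} and duality for $X^\circ$ give
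\[H^k(B,\infty)\cong H^k_c(X^\circ)\cong H_{3-k}(X^\circ)\cong H_{3-k}(B).\]
The spaces $B_i$ are $\pi_1$--injective in $B$. Using \eqref{eq:degree}, the proof of Lemma~\ref{lem:cut} therefore shows that cap product gives $H^k(B_i,\infty)\cong H_{3-k}(B_i,F)$ for all $\Q[\pi_1B_i]$--modules.

Now take coefficients in $\cM$. Excision and naturality of cap products give a ladder of exact sequences which commutes up to sign:
\[\begin{array}{ccccc}
H^k(B_i,\infty)&\to&H^k(X_i)&\to&\check H^k(L_i)\\
\downarrow&&\downarrow&&\downarrow\\
H_{3-k}(B_i,F)&\to&H_{3-k}(X_i,F)&\to&H_{3-k}(O_i,O_i\ssm L_i).
\end{array}\]
The right-hand arrow is Alexander duality in the generalized manifold $O_i$. The five lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drill}]
The space $X_1$ lies in $(X\ssm L_2)\cup_{X^\circ}B$. This larger space has the rational homology of $X\ssm L_2$, and its fundamental group is the quotient of $\pi_1(X\ssm L_2)$ by the normal closure of $\rad\pi_1X^\circ$. The corresponding statements hold for $X_2$. So Lemma~\ref{lem:spines}\eqref{s:factor} has two consequences:
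\begin{enumerate}[(a)]
\item the map $H_2(X_i;\Q)\to H_2(X^+;\Q)$ is zero;
\item the map $\pi_1X_i\to\pi_1X^+$ factors through a free group.
\end{enumerate}
By \eqref{eq:degree} and the Mayer--Vietoris sequence, the map in (a) is also injective. Hence $H_2(X_i;\Q)=0$.

Let $K_i$ be a classifying space for $\pi_1X_i/\rad\pi_1X_i$, obtained by attaching cells to $X_i$. By Lemma~\ref{lem:sides}, the cohomology of $X_i$ with rational local coefficients vanishes above degree two. So Lemma~\ref{lem:acyclic} shows that $X_i\to K_i$ is an isomorphism on homology and cohomology with coefficients in any $\Q[\pi_1K_i]$--module. By Lemma~\ref{lem:sides} again, $(K_i,F)$ is a rational pair, and its fundamental group is locally indicable.

By (b), $\rad\pi_1X_i$ has trivial image in $\pi_1X^+$. Van Kampen's theorem now shows that the composite
\[X\to X^+\to K_1\cup_FK_2\]
is an isomorphism on fundamental groups. The second assertion of the theorem is \eqref{eq:degree}.
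\end{proof}

\section{Notation index}\label{sec:notation}

\begin{itemize}
\item $(K,\Sigma)$ is a rational pair; see Definition~\ref{def:pair}.
\item $\rad H$ is the smallest normal subgroup of $H$ with locally indicable quotient.
\item $W$, $D$, $\varphi$, $\Xi$, $u$ and admissible subgroups are fixed in Assumption~\ref{ass}.
\item $N(C)$ is the neighborhood of a $C$--orbit outside which deep components are stable; see Lemma~\ref{lem:stable}.
\item $\Omega$ is the set of rays on which walls are compared, and $\Theta(C)$ is the forest of Lemma~\ref{lem:theta}. Connected subsets of $\Omega$ are introduced in Definition~\ref{def:conn}.
\item $U(e)$ is the set of rays beyond an edge of a wall tree, and $r_\pm$ are the complexities reduced by unfolding; see Definition~\ref{def:walltree}.
\item $X^\circ=X\ssm(L_1\cup L_2)$ is the drilled space; see Lemma~\ref{lem:spines}.
\item $X^+=X_1\cup_FX_2$ is obtained from $X$ by replacing $X^\circ$ with a $K(W,1)$.
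\end{itemize}

\end{document}
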